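\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\setcitestyle{authoryear,open={[},close={]}}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sd}{\mathbb S^d}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Stability results with optimal constants for Sobolev's inequality under a moment constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Sobolev's inequality on the sphere $\Sd$ when the center of mass of $|u|^{2d/(d-2)}$ vanishes, which can always be arranged by a conformal transformation. In dimension $d\ge40$, we prove that the constant improves by exactly the factor $2^{2/d}$. This is the counterpart for Sobolev's inequality of the Chang--Yang conjecture for Onofri's inequality. It is also a global stability estimate with an explicit \emph{optimal} constant: the deficit is at least $1-2^{-2/d}$ times the Fisher information relative to the best matching Aubin--Talenti function. In every dimension $d\ge3$, we obtain the same constant for even functions and we remove the $\varepsilon$ from Aubin's inequality. An optimal decay estimate for the heat equation follows.
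\end{abstract}

\section{Introduction}\label{Sec:Intro}

Much work has gone into \emph{explicit stability estimates for Sobolev's inequality} since \cite{BE} answered the question of \cite{BL} by a compactness argument. In \cite{DT}, the deficits of the logarithmic Sobolev inequality and of subcritical Gagliardo--Nirenberg inequalities are bounded from below by comparing a function with the optimal profile that has the same second moment, and the critical exponent is pointed out as a case in which entropy methods had given no improvement. That case was reached by \cite{BDNS} under a tail condition, and without any condition by \cite{DEFFL}, with a constant of the right order in the dimension. None of these constants is optimal. The best constant of Bianchi and Egnell is attained, and is given neither by the linearized problem nor by a pair of concentrating bubbles \citep{K1,K2}. Its value is unknown. Here we go back to the idea of selecting the comparison profile by moment conditions, and we show that it leads to a stability problem which can be solved exactly.

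The natural moments in the critical case are those of \cite{Aubin}. Let $p=2d/(d-2)$ and $A=d(d-2)/4$. On the sphere with its uniform probability measure $d\omega$, Sobolev's inequality reads $\|\nabla u\|_2^2\ge A\,(\|u\|_p^2-\|u\|_2^2)$. Aubin proved that, if $\int x\,|u|^p\,d\omega=0$, then for any $\varepsilon>0$,
\[
\|u\|_p^2\le\big(2^{-2/d}+\varepsilon\big)\,A^{-1}\,\|\nabla u\|_2^2+B_\varepsilon\,\|u\|_2^2\,.
\]
\cite{CY91} showed that the last coefficient can be taken equal to $1$ if $2^{-2/d}+\varepsilon$ is replaced by an unspecified number smaller than $1$. Can both coefficients be optimal at the same time? For Onofri's inequality on $\mathbb S^2$, this is the conjecture arising from \cite{CY87} and proved by \cite{GM}. For Sobolev's inequality, a numerical computation of \cite{DEL} for even functions in dimension $5$ points to a positive answer.

Our main result, Theorem~\ref{Thm:Main}, gives a positive answer in all dimensions $d\ge40$:
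\begin{equation}\label{Main}
\|\nabla u\|_2^2\ge2^{2/d}\,A\,\big(\|u\|_p^2-\|u\|_2^2\big)\quad\mbox{if}\quad\int x\,|u|^p\,d\omega=0\,.
\end{equation}
The constraint only fixes the conformal invariance. Hence \eqref{Main} is a stability result for \emph{all} functions, with no smallness or tail assumption. To our knowledge, it is the first global stability estimate for this inequality whose optimal constant is known explicitly. We do not prove \eqref{Main} in full generality for $3\le d\le39$. In those dimensions we prove it for even functions, and we show for general functions that Aubin's inequality holds with $\varepsilon=0$.

For constraints on moments of higher order, we refer to \cite{HW}. An Onofri inequality in which the center of mass appears as a correction is due to \cite{CG}, and the form of Theorem~\ref{Thm:Main} is inspired by it. The recent paper \cite{DS} discusses what is known about optimal stability constants. The distance used by \cite{DEFFL} is not the one used here, and our result does not contain theirs.

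\medskip Let us describe the method. With the \emph{Fisher information} $\mathcal I=\|\nabla u\|_2^2$ and the \emph{entropy} $\mathcal E=\|u\|_p^2-\|u\|_2^2$, an improved inequality $\mathcal I\ge\Lambda\,\mathcal E$ is the same thing as the bound
\[
\mathcal I-A\,\mathcal E\ge\Big(1-\frac A\Lambda\Big)\,\mathcal I
\]
on the deficit. Two very different configurations saturate \eqref{Main}: the constants, and two bubbles concentrating at antipodal points. The usual tools are poorly suited to this situation, as symmetrization and the fast diffusion flow both destroy the constraint. We replace the constraint by a quadratic penalization and study the covariance matrix of the limit of $|u_n|^p\,d\omega$ along a minimizing sequence. The second variation shows that its eigenvalues are either of order $1/d$ or larger than $1/2$. If they are all small, a trace inequality and a second moment estimate of Shannon type force the limit to be constant. If one of them is large, a partition of unity with three elements forces it to be a pair of antipodal Dirac masses.

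Several ingredients are classical. Partitions of unity were used by \cite{Aubin}. Testing a second variation with the coordinate functions comes from \cite{Hersch}, \cite{CY87} and \cite{FL}, and averaging it over conformal vector fields is the method of Lawson and Simons. To our recollection, second variations at constrained minimizers also appear in the work of Gui, Li, Wei and Ye on Beckner's version of the Chang--Yang conjecture.

Section~\ref{Sec:Aubin} deals with Aubin's inequality, Section~\ref{Sec:Main} with the main result and Section~\ref{Sec:Even} with even functions. Consequences on the Euclidean space and for the heat equation are collected in Section~\ref{Sec:Consequences}.

\section{An improved version of Aubin's inequality}\label{Sec:Aubin}

Let $d\ge3$ and let $d\omega$ be the uniform probability measure on $\Sd\subset\R^{d+1}$. Functions are real valued and $\|\cdot\|_r$ is the norm of $\mathrm L^r(\Sd,d\omega)$. With $p=\frac{2d}{d-2}$ and $A=\frac{d(d-2)}4$, the sharp \emph{Sobolev inequality} of Aubin and Talenti is
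\begin{equation}\label{Sobolev}
\|\nabla u\|_2^2+A\,\|u\|_2^2\ge A\,\|u\|_p^2\quad\forall\,u\in\mathrm H^1(\Sd)\,.
\end{equation}
We define the \emph{center of mass} of $u\ne0$ by
\[
b[u]:=\|u\|_p^{-p}\int x\,|u|^p\,d\omega\in\R^{d+1}\,.
\]
Consider Lipschitz functions $\chi_j$ such that $\sum_j\chi_j^2=1$ and $\sum_j|\nabla\chi_j|^2=L$ for some constant $L$. The sums may be integrals over a parameter. Since $\sum_j\chi_j\nabla\chi_j=0$, applying \eqref{Sobolev} to each $\chi_ju$ gives the \emph{localization formula}
\begin{equation}\label{IMS}
\|\nabla u\|_2^2+(A+L)\,\|u\|_2^2\ge A\sum_j\|\chi_ju\|_p^2\,.
\end{equation}
A suitable choice of the partition gives Aubin's inequality with $\varepsilon=0$.

\begin{prop}\label{Prop:Aubin}
For any $d\ge3$ and any $u\in\mathrm H^1(\Sd)\setminus\{0\}$,
\[
\|\nabla u\|_2^2+(A+d)\,\|u\|_2^2\ge A\,\Big(\frac2{1+|b[u]|^2}\Big)^{2/d}\,\|u\|_p^2\,.
\]
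\end{prop}

For even functions, estimates of this type are classical: see \cite{Hebey}.

\begin{proof}
Assume that $\|u\|_p=1$ and let $d\mu=|u|^p\,d\omega$. For $w\in\Sd$, let $\chi_w(x)=\sqrt{2(d+1)}\,(w\cdot x)_+$. Then $\int\chi_w^2\,d\omega(w)=1$ and $\int|\nabla\chi_w|^2\,d\omega(w)=d$. Since $s_+t_+\le\frac14(s+t)_+^2$, we also have
\[
\int\chi_w(x)\,\chi_w(y)\,d\omega(w)\le\frac{|x+y|^2}4=\frac{1+x\cdot y}2\,,
\]
so that $\int\|\chi_w\|_{\mathrm L^1(\mu)}^2\,d\omega(w)\le\frac12(1+|b[u]|^2)$. We use H\"older's inequality in $x$, to interpolate $\mathrm L^2(\mu)$ between $\mathrm L^p(\mu)$ and $\mathrm L^1(\mu)$, and then in $w$. This gives
\[
1=\int\|\chi_w\|_{\mathrm L^2(\mu)}^2\,d\omega(w)\le\Big(\int\|\chi_w\|_{\mathrm L^p(\mu)}^2\,d\omega(w)\Big)^{\frac d{d+2}}\Big(\frac{1+|b[u]|^2}2\Big)^{\frac2{d+2}}.
\]
As $\|\chi_w\|_{\mathrm L^p(\mu)}=\|\chi_wu\|_p$, the result follows from \eqref{IMS}.
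\end{proof}

The factor $2^{2/d}$ cannot be increased. By truncating Aubin--Talenti functions, we find $v_n$ supported in a cap of radius $1/n$ with $\|v_n\|_p=1$ and $\|\nabla v_n\|_2^2\to A$. The even functions $u_n(x)=v_n(x)+v_n(-x)$ satisfy
\begin{equation}\label{TwoBubbles}
b[u_n]=0\,,\quad\frac{\|u_n\|_2}{\|u_n\|_p}\to0\,,\quad\frac{\|\nabla u_n\|_2^2}{\|u_n\|_p^2}\to2^{1-2/p}A=2^{2/d}A\,.
\end{equation}
The coefficient $A+d$ in Proposition~\ref{Prop:Aubin} is not optimal. Our next goal is to replace it by $2^{2/d}A$, which is the smallest value allowed by constant functions.

\section{Stability results for Sobolev's inequality on the sphere}\label{Sec:Main}

\begin{thm}\label{Thm:Main}
Let $d\ge40$ and $\theta=\frac{9\,(d-2)}{5\,d^2}$. For any $u\in\mathrm H^1(\Sd)\setminus\{0\}$,
\begin{equation}\label{Penalized}
\|\nabla u\|_2^2\ge2^{2/d}\,A\,\Big(e^{-\theta\,|b[u]|^2}\,\|u\|_p^2-\|u\|_2^2\Big)\,,
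\end{equation}
with equality only for constant functions. In particular \eqref{Main} holds, and its constant is optimal.

Moreover, assume that $\|u_n\|_p=1$ and that the difference of the two sides of \eqref{Penalized} tends to $0$ along $(u_n)$. Then, up to a subsequence, either $\|\nabla u_n\|_2\to0$, or $|u_n|^p\,d\omega\rightharpoonup\frac12\,(\delta_e+\delta_{-e})$ for some $e\in\Sd$.
\end{thm}

Optimality follows from \eqref{TwoBubbles}. The rest of this section contains the proof of the other statements. We set
\[
c:=2^{2/d}-1\,,\quad k:=\frac9{5\,d}\,,\quad\mbox{so that}\quad\theta\,p=2\,k\,.
\]
The quantity $c\,d$ decreases to $2\log2$ as $d\to\infty$. For $d\ge40$ we therefore have
\begin{equation}\label{Numbers}
1.38\le c\,d\le1.411\,,\quad\theta\,d\ge1.71\,,\quad c\le0.83\,\theta\,,\quad k\le0.045\,.
\end{equation}
We write $x_e=x\cdot e$ and $b_e=b\cdot e$, and $\|Z\|$ denotes the Hilbert--Schmidt norm of a matrix $Z$.

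\subsection{Minimizing sequences}\label{Sec:Sequences}

Let us define
\[
\mathcal Q[v]:=\frac1A\,\|\nabla v\|_2^2+(1+c)\,\|v\|_2^2\,,\quad\mathcal G[v]:=\log\frac{\mathcal Q[v]}{\|v\|_p^2}+\theta\,|b[v]|^2\,.
\]
Inequality~\eqref{Penalized} means that $\mathcal G\ge\log(1+c)$. From \eqref{Sobolev} and the choice $v=1$, we know that $0\le\inf\mathcal G\le\log(1+c)$.

Let $(u_n)$ be any minimizing sequence with $\|u_n\|_p=1$. It is bounded in $\mathrm H^1(\Sd)$. Up to a subsequence, $u_n\to u$ in $\mathrm L^2$, $|u_n|^p\,d\omega$ converges weakly to a probability measure $\mu$, and $\mathcal Q[u_n]\to\kappa$. The measure $\mu$ may have atoms and $u$ may vanish: no compactness is claimed. We introduce
\[
b:=\int x\,d\mu\,,\quad\Sigma:=\int(x-b)\otimes(x-b)\,d\mu\,,\quad Z:=(d+1)\,\Sigma-\Id+b\otimes b\,,
\]
\[
N:=\|u\|_2^2\,,\quad D:=1-(1+c)\,\frac N\kappa=\lim_{n\to\infty}\frac{\|\nabla u_n\|_2^2}{A\,\kappa}\in[0,1]\,.
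\]
Notice that $\tr\Sigma=1-|b|^2$ and $\tr Z=-\,d\,|b|^2$.

Sobolev's inequality gives $\kappa\ge1+c\,N$. On the other hand, $\log\kappa+\theta\,|b|^2=\inf\mathcal G\le\log(1+c)$. Eliminating $N$, we find
\begin{equation}\label{kappa}
\frac{1+c}{1+c\,D}\le\kappa\le(1+c)\,e^{-\theta\,|b|^2}\,.
\end{equation}
In particular $\theta\,|b|^2\le c\,D$, and
\begin{equation}\label{bN}
|b|^2\le0.83\,D\,,\quad N\ge\frac{1-D}{1+c\,D}\,.
\end{equation}
All the information that we need from minimality is contained in the next lemma.

\begin{lem}\label{Lem:Variation}
Every eigenvalue $\sigma$ of $\Sigma$ satisfies
\begin{equation}\label{Dichotomy}
\mbox{either}\quad(d-3)\,\sigma\le\frac N\kappa\quad\mbox{or}\quad\sigma>\frac12\,.
\end{equation}
In addition, we have
\begin{equation}\label{Trace}
d\,D\le\big(d-k\,(d-4)\big)\,|b|^2+k\,\|Z\|^2\,.
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: deformations.} The linear forms
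\[
q_n(f):=\frac1A\int\nabla u_n\cdot\nabla(f\,u_n)\,d\omega+(1+c)\int f\,u_n^2\,d\omega
\]
are uniformly bounded on $C^1(\Sd)$. After a further extraction they converge pointwise to a linear form $q$, with $q(1)=\kappa$. For a smooth function $\psi$, we have $\mathcal Q[\psi\,u_n]=q_n(\psi^2)+A^{-1}\int|\nabla\psi|^2\,u_n^2\,d\omega$.

For $e\in\Sd$ and $s\in\R$, consider the conformal map $\Phi_s$ of $\Sd$, with conformal factor $J_s$, given by
\[
\Phi_s(x)=J_s(x)\,\Big(x+\big(\sinh s+(\cosh s-1)\,x_e\big)\,e\Big)\,,\quad J_s(x)=\frac1{\cosh s+x_e\sinh s}\,.
\]
Define $v_s$ by $v_s\circ\Phi_s=J_s^{-(d-2)/2}\,v$. Both sides of \eqref{Sobolev} are invariant under $v\mapsto v_s$. Moreover, $|v_s|^p\,d\omega$ is the image of $|v|^p\,d\omega$ under $\Phi_s$, and $\|v_s\|_2^2=\int J_s^2\,v^2\,d\omega$. For $\psi>0$, we let $n\to\infty$ in $\mathcal G[(\psi\,u_n)_s]\ge\inf\mathcal G$ and find that
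\begin{multline*}
G(\psi,s):=\log\Big(q(\psi^2)+\frac1A\int|\nabla\psi|^2\,u^2\,d\omega+c\int(J_s^2-1)\,\psi^2\,u^2\,d\omega\Big)\\
-\frac2p\,\log\int\psi^p\,d\mu+\theta\,\bigg|\frac{\int\Phi_s\,\psi^p\,d\mu}{\int\psi^p\,d\mu}\bigg|^2
\end{multline*}
is minimal at $(\psi,s)=(1,0)$. We shall use the expansions
\begin{align*}
J_s^2&=1-2\,s\,x_e+s^2\,(3\,x_e^2-1)+O(s^3)\,,\\
\Phi_s&=x+s\,(e-x_e\,x)+s^2\,\big(x_e^2\,x-\tfrac12\,x-\tfrac12\,x_e\,e\big)+O(s^3)\,.
\end{align*}

\emph{Step 2: first variations.} The variation in $\psi$ shows that, for any smooth function $f$,
\begin{equation}\label{EL}
q(f)=\kappa\int K\,f\,d\mu\quad\mbox{with}\quad K(x):=1-2\,k\,b\cdot(x-b)\,.
\end{equation}
Since $b\cdot(x-b)\le|b|-|b|^2\le\frac14$, we have $K\ge1-\frac k2$. The variation in $s$ gives
\[
\frac c\kappa\int x_e\,u^2\,d\omega=\theta\int(b_e-x_e\,b\cdot x)\,d\mu\quad\forall\,e\in\Sd\,.
\]
With $W:=\int(b\cdot x)^2\,d\mu$, it follows that
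\begin{equation}\label{KW}
\frac{c\,d}\kappa\int(b\cdot x)\,u^2\,d\omega=k\,(d-2)\,\big(|b|^2-W\big)\,.
\end{equation}

\emph{Step 3: second variation.} Take $\psi=1+\varepsilon\,\phi$ with $\phi=x_e-b_e$, and $s=\alpha\,\varepsilon$. Since $\int\phi\,d\mu=0$, the vector in the last term of $G$ is $b+\varepsilon\,b_1+\varepsilon^2\,b_2+O(\varepsilon^3)$, where
\begin{gather*}
b_1=p\,\Sigma\,e+\alpha\,(e-\Sigma\,e-b_e\,b)\,,\qquad b_2=\frac{p\,(p-1)}2\int\phi^2\,(x-b)\,d\mu+R\,,\\
R=\int\Big(-\,p\,\alpha\,\phi\,x_e\,x+\alpha^2\,\big(x_e^2\,x-\tfrac12\,x-\tfrac12\,x_e\,e\big)\Big)\,d\mu\,.
\end{gather*}
We compute the coefficient of $\varepsilon^2$ in each of the three terms of $G$. In the first one we discard the nonpositive contribution of the second derivative of the logarithm. By \eqref{EL}, the coefficient is then at most
\[
\int K\,\phi^2\,d\mu+\frac1{A\,\kappa}\int|\nabla\phi|^2\,u^2\,d\omega+\frac c\kappa\int\big(\alpha^2\,(3\,x_e^2-1)-4\,\alpha\,x_e\,\phi\big)\,u^2\,d\omega\,.
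\]
In the second term it is $-\,(p-1)\int\phi^2\,d\mu$. In the third one it is
\[
\theta\,\big(|b_1|^2+2\,b\cdot R\big)+(p-1)\int(1-K)\,\phi^2\,d\mu\,.
\]
The sum is nonnegative. We multiply it by $A$, and use $(p-2)\,A=d$, $\theta A=\frac k4\,(d-2)^2$ and $|\nabla\phi|^2=1-x_e^2$, to get
\begin{multline}\label{Second}
d\int K\,\phi^2\,d\mu\le\frac1\kappa\int(1-x_e^2)\,u^2\,d\omega+\frac{c\,A}\kappa\int\big(\alpha^2\,(3\,x_e^2-1)-4\,\alpha\,x_e\,\phi\big)\,u^2\,d\omega\\
+\frac k4\,(d-2)^2\,\big(|b_1|^2+2\,b\cdot R\big)\,.
\end{multline}

\emph{Step 4: proof of \eqref{Dichotomy}.} Let $\Sigma\,e=\sigma\,e$ and $\alpha=0$. Then \eqref{Second} implies
\[
F(\sigma):=\sigma\,\big(d-0.9-1.8\,d\,\sigma\big)\le\frac N\kappa\le1\,.
\]
The function $F$ is concave, with
\[
F(1.1/d)=1.1\,(1-2.88/d)>1\quad\mbox{and}\quad F(1/2)=d/20-0.45>1\,.
\]
Hence either $\sigma>1/2$, or $\sigma<1.1/d$. In the latter case $F(\sigma)\ge(d-3)\,\sigma$.

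\emph{Step 5: proof of \eqref{Trace}.} Now let $\alpha=-\,\frac2{d-2}$, which is the choice that leaves constant functions unchanged at first order. Then
\[
b_1=\frac2{d-2}\,Z\,e\,,\quad R=\frac4{(d-2)^2}\int\big(d\,\phi\,x_e\,x+x_e^2\,x-\tfrac12\,x-\tfrac12\,x_e\,e\big)\,d\mu\,.
\]
We sum \eqref{Second} as $e$ runs over an orthonormal basis of $\R^{d+1}$. We have
\[
\sum_ex_e\,\phi=1-b\cdot x\,,\quad\sum_e\phi^2=1-|b|^2-2\,b\cdot(x-b)\,,
\]
so that the left hand sides add up to $d\,(1-|b|^2+4\,k\,b\cdot\Sigma\,b)\ge d\,(1-|b|^2)$. The three terms of the right hand side add up, respectively, to
\[
\frac{d\,N}\kappa\,,\qquad\frac{c\,d}\kappa\,\Big(N-2\int(b\cdot x)\,u^2\,d\omega\Big)\,,\qquad k\,\|Z\|^2+k\,d\,\big(|b|^2-2\,W\big)\,.
\]
Using \eqref{KW} and the definition of $D$, we arrive at
\[
d\,(1-|b|^2)\le d\,(1-D)-k\,(d-4)\,|b|^2-4\,k\,W+k\,\|Z\|^2\,,
\]
which implies \eqref{Trace}.
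\end{proof}

\subsection{A first case: all eigenvalues of $\Sigma$ are small}\label{Sec:Small}

Shannon's inequality bounds an entropy in terms of second moments. We need the following version of it on the sphere.

\begin{lem}\label{Lem:Shannon}
For any symmetric positive definite matrix $B$ of size $d+1$,
\[
N^{p/2}\le(\det B)^{-\frac1{d+1}}\int x\cdot B\,x\;d\mu\,.
\]
\end{lem}

\begin{proof}
Let $w(x)=x\cdot B\,x$. Computing the volume of the ellipsoid $\{w\le1\}$ in polar coordinates gives $\int w^{-(d+1)/2}\,d\omega=(\det B)^{-1/2}$. By H\"older's and Jensen's inequalities,
\[
\|u_n\|_2^p\le\Big(\int w^{-\frac{d-2}2}\,d\omega\Big)^{\frac2{d-2}}\int w\,|u_n|^p\,d\omega\le(\det B)^{-\frac1{d+1}}\int w\,|u_n|^p\,d\omega\,.
\]
It remains to let $n\to\infty$.
\end{proof}

Assume that the first alternative in \eqref{Dichotomy} holds for all eigenvalues. We are going to prove that $D=0$.

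Let $\eta:=3/d\le0.075$. For $d\ge40$ we have $d^2\,(d+1)\le(d^2-9)\,(d+1.38)$. By \eqref{Numbers}, this gives $d+1\le(d-3)\,(1+c)\,(1+\eta)$, and so $(d+1)\,\Sigma\le(1+\eta)\,(1-D)\,\Id$. Since $|b|^2\le D$ by \eqref{bN}, we obtain
\[
-\,\Id\le Z\le\eta\,\Id\,.
\]

We start with a rough bound on $D$. Every eigenvalue $\zeta$ of $Z$ satisfies $\zeta^2\le\eta-(1-\eta)\,\zeta$, so that $\|Z\|^2\le(d+1)\,\eta+d\,|b|^2$. Then \eqref{Trace} and \eqref{bN} give
\[
d\,D\le(d+4\,k)\,|b|^2+k\,(d+1)\,\eta\le0.83\,(d+0.18)\,D+0.14\,.
\]
Hence $D\le1/40$. By \eqref{bN} again, $N$ is positive and
\begin{equation}\label{logN}
\frac{d+1}{d-2}\,\log\frac1N\le\frac{41}{38}\,\Big(\frac D{1-D}+c\,D\Big)\le1.15\,D\,.
\end{equation}

Next we bound $\|Z\|^2$ by a multiple of $D$. We apply Lemma~\ref{Lem:Shannon} with $B=\Id-Z$. From $(d+1)\int x\otimes x\,d\mu=\Id+Z+d\,b\otimes b$ and $\log(1-t)\le-\,t$, we get
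\[
\frac{d\,(d+1)}{d-2}\,\log N\le-\,\|Z\|^2-d\,b\cdot Z\,b-\tr Z-\log\det(\Id-Z)\,.
\]
For $\zeta\le\eta$, we have $-\,\zeta-\log(1-\zeta)\le\frac{\zeta^2}{2\,(1-\eta)}\le0.55\,\zeta^2$. We also know that $-\,b\cdot Z\,b\le|b|^2$. With \eqref{logN}, this proves that $0.45\,\|Z\|^2\le d\,(1.15\,D+|b|^2)$, that is,
\[
k\,\|Z\|^2\le4.6\,D+4\,|b|^2\,.
\]
We insert this estimate in \eqref{Trace}. Since $k\,(d-4)\ge1.62$, we find
\[
d\,D\le(d+2.38)\,|b|^2+4.6\,D\le(0.83\,d+6.58)\,D\,.
\]
As $0.17\,d\ge6.8$, the only possibility is $D=0$. Thus $\|\nabla u_n\|_2\to0$, and \eqref{kappa} shows that $\kappa=1+c$ and $b=0$.

\subsection{A second case: $\Sigma$ has a large eigenvalue}\label{Sec:Large}

On $[-1,1]$, consider the binomial weights
\[
w_\pm(t)=\frac{(1\pm t)^2}4\,,\quad w_0(t)=\frac{1-t^2}2\,,
\]
whose sum is $1$. For a probability measure $\nu$ on $[-1,1]$, let $P_j=\int w_j\,d\nu$ and define the \emph{mutual information}
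\[
\mathsf M[\nu]:=\sum_{j\in\{+,0,-\}}\int w_j\,\log\frac{w_j}{P_j}\,d\nu\,,
\]
where terms with $P_j=0$ are omitted.

\begin{lem}\label{Lem:Information}
Let $a=\int t\,d\nu$ and $z=\int(1-t^2)\,d\nu$. If $z+a^2\le\frac12$, then
\[
\mathsf M[\nu]\ge\log2-0.55\,z-0.8\,a^2\,.
\]
\end{lem}

\begin{proof}
Let $H$ be the Shannon entropy of a probability vector and $h(r)=H(r,1-r)$. Recall that
\begin{equation}\label{Series}
h\Big(\frac{1+t}2\Big)=\log2-\sum_{n\ge1}\frac{t^{2n}}{2n\,(2n-1)}\quad\forall\,t\in[-1,1]\,.
\end{equation}
Hence $H(w(t))=2\,h\big(\frac{1+t}2\big)-\frac{1-t^2}2\,\log2$ is a concave function of $t^2$. With $m=\sqrt{1-z}$, Jensen's inequality gives
\[
\mathsf M[\nu]=H(P)-\int H(w(t))\,d\nu\ge H(P)-H(w(m))\,.
\]
The vectors $P$ and $w(m)$ have the same component $P_0=w_0(m)=z/2$, and $P_+-P_-=a$. Therefore
\[
\mathsf M[\nu]\ge\Big(1-\frac z2\Big)\,\Big(h\Big(\frac{1+g}2\Big)-h(r)\Big)\quad\mbox{with}\quad g=\frac a{1-z/2}\,,\quad r=\frac{(1-m)^2}{2\,(1+m^2)}\,.
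\]
Since $a^2\le\frac12-z$, we have $g^2\le\frac12$, and \eqref{Series} yields
\[
h\Big(\frac{1+g}2\Big)\ge\log2-\frac{g^2}2-\Big(\log2-\frac12\Big)\,g^4\ge\log2-0.6\,g^2\,.
\]
Moreover $(1-z/2)\,g^2\le\frac43\,a^2$.

Since $m^2\ge\frac12$, we have $r\le0.03$. The function $\sqrt r\,\log(e/r)$ is increasing on $(0,0.03]$, where it is less than $0.781$. Hence $h(r)\le r\log(e/r)\le0.8\,\sqrt{r\,(1-r)}$. Finally, $(1-z/2)\,\sqrt{r\,(1-r)}=z/4$. Collecting these estimates, we obtain
\[
\mathsf M[\nu]\ge\log2-\big(\tfrac12\log2+0.2\big)\,z-0.8\,a^2\,,
\]
and $\frac12\log2+0.2<0.55$.
\end{proof}

Assume now that $\Sigma\,e=\sigma\,e$ with $\sigma>1/2$ and $|e|=1$. As $\tr\Sigma\le1$, the $d$ other eigenvalues satisfy the first alternative in \eqref{Dichotomy}. Their sum is $y:=1-|b|^2-\sigma$, and so
\begin{equation}\label{Nlower}
N\ge\frac{d-3}d\,\kappa\,y\ge0.925\,\kappa\,y\,.
\end{equation}

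Let $\nu$ be the image of $\mu$ under $x\mapsto x_e$. The functions $\chi_j(x)=\sqrt{w_j(x_e)}$ are Lipschitz on $\Sd$, and
\[
\sum_j|\nabla\chi_j|^2=\frac{1-x_e^2}2+\frac{x_e^2}2=\frac12\quad\mbox{a.e.}
\]
We apply \eqref{IMS} to $u_n$, let $n\to\infty$, and use Jensen's inequality twice:
\begin{align*}
\kappa-\Big(c-\frac1{2A}\Big)\,N&\ge\sum_j\Big(\int w_j^{p/2}\,d\nu\Big)^{2/p}\\
&\ge\sum_jP_j\,\exp\Big(\frac2d\int\frac{w_j}{P_j}\,\log\frac{w_j}{P_j}\,d\nu\Big)\ge\exp\Big(\frac2d\,\mathsf M[\nu]\Big)\,.
\end{align*}
Here $c>\frac1{2A}$. We insert \eqref{Nlower}, take logarithms, and use \eqref{kappa} and \eqref{Numbers}. This gives
\[
\mathsf M[\nu]\le\log2-\frac{\theta\,d}2\,|b|^2-0.925\,\Big(\frac{c\,d}2-\frac1{d-2}\Big)\,y\le\log2-0.85\,|b|^2-0.6\,y\,.
\]
On the other hand, Lemma~\ref{Lem:Information} applies with $a=b_e$ and $z=y+|b|^2-b_e^2$, because $z+a^2=1-\sigma<\frac12$. It shows that
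\[
\mathsf M[\nu]\ge\log2-0.8\,|b|^2-0.55\,y\,.
\]
The two bounds force $b=0$ and $y=0$. Hence $\sigma=1$ and $\mu=\frac12\,(\delta_e+\delta_{-e})$. Then $\mathsf M[\nu]=\log2$, and $\kappa\ge2^{2/d}=1+c$.

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
By Lemma~\ref{Lem:Variation}, one of the two cases above occurs. In both of them $\inf\mathcal G=\log\kappa+\theta\,|b|^2\ge\log(1+c)$, which is \eqref{Penalized}. A sequence as in the statement is a minimizing sequence for $\mathcal G$, and the two cases give the two announced behaviors. If a function achieves equality, we apply this to the constant sequence. The measure $\mu$ then has no atom, so we are in the first case and the function is constant.
\end{proof}

\section{The case of even functions}\label{Sec:Even}

For even functions, no restriction on the dimension is needed.

\begin{thm}\label{Thm:Even}
Let $d\ge3$. Any $u\in\mathrm H^1(\Sd)$ such that $u(-x)=u(x)$ satisfies
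\[
\|\nabla u\|_2^2\ge2^{2/d}\,A\,\big(\|u\|_p^2-\|u\|_2^2\big)\,,
\]
and the constant is optimal.
\end{thm}

This confirms the numerical value of \cite{DEL}. In the language of \cite{Hebey}, it means that the second best constant in the sharp Sobolev inequality on $\R\mathbb P^d$ is $\mathrm{Vol}(\R\mathbb P^d)^{-2/d}$.

The proof rests on the solution of the isoperimetric problem in $\R\mathbb P^d$ by \cite{Viana}, which is due to \cite{RR} if $d=3$. Lifted to the sphere, it says the following: \emph{among even subsets of $\Sd$ of given measure, the least perimeter is achieved by one of the tubes $\{x_1^2+\dots+x_{j+1}^2>\cos^2r\}$, with $0\le j\le d-1$ and $0<r<\pi/2$.}

\begin{proof}
Perimeters are normalized like $d\omega$. For $v\in(0,1)$, let $\mathsf P_j(v)$ be the perimeter of the $j$-th tube of measure $v$, and let $\mathsf P_*(v)$ be the perimeter of a cap of measure $v$. We claim that
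\begin{equation}\label{Iso}
\mathsf P_j(v)\ge2^{1/d}\,\mathsf P_*(v)\quad\mbox{for}\quad0\le j\le d-1\,.
\end{equation}
With $l=d-1-j$, the perimeter $\mathsf P_j$ is proportional to $\cos^jr\,\sin^lr$, and $dv/dr=\mathsf P_j$. A direct computation shows that $Y_j:=\mathsf P_j^{d/(d-1)}$ and $Y_*:=\mathsf P_*^{d/(d-1)}$, as functions of $v$, solve
\[
Y_j''=-\,d\,\Big(1+\frac{j\,l}{(d-1)^2}\,(\tan r+\cot r)^2\Big)\,Y_j^{\frac2d-1}\,,\qquad Y_*''=-\,d\,Y_*^{\frac2d-1}\,.
\]

In particular $Y_*$ is concave, so that $Y_*(v/2)\ge Y_*(v)/2$. As $\mathsf P_0(v)=2\,\mathsf P_*(v/2)$, this is \eqref{Iso} for $j=0$. The case $j=d-1$ follows by taking complements.

If $1\le j\le d-2$, the parenthesis in the equation for $Y_j$ is at least
\[
1+\frac{4\,(d-2)}{(d-1)^2}\ge1+\frac2d\ge2^{2/d}\,.
\]
The function $Y:=2^{1/(d-1)}\,Y_*$ solves $Y''=-\,d\,2^{2/d}\,Y^{2/d-1}$, and $Y-Y_j$ vanishes at $v=0$ and $v=1$. At any point where $Y>Y_j$, we have $(Y-Y_j)''>0$ because $\frac2d-1<0$. Hence $Y-Y_j$ has no positive maximum, and \eqref{Iso} is proved.

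Let $u$ be smooth and even, and let $u^*$ be the symmetric decreasing rearrangement of $|u|$. The level sets of $|u|$ are even. By \eqref{Iso} and Viana's theorem, their perimeters are at least $2^{1/d}$ times those of the corresponding level sets of $u^*$. The coarea formula then gives $\|\nabla u\|_2^2\ge2^{2/d}\,\|\nabla u^*\|_2^2$, as in the usual proof of the P\'olya--Szeg\H o inequality (see \cite{BM}). We conclude by applying \eqref{Sobolev} to $u^*$, and by density. Optimality follows from \eqref{TwoBubbles}.
\end{proof}

\section{Some consequences}\label{Sec:Consequences}

\subsection{Euclidean case: the best matching Aubin--Talenti function}

For $\lambda>0$ and $y\in\R^d$, consider the Aubin--Talenti function and the inverse stereographic projection
\[
g_{\lambda,y}(\xi)=\Big(\frac{2\,\lambda}{\lambda^2+|\xi-y|^2}\Big)^{\frac{d-2}2}\,,\quad\Pi_{\lambda,y}(\xi)=\frac{\big(2\,\lambda\,(\xi-y),\;\lambda^2-|\xi-y|^2\big)}{\lambda^2+|\xi-y|^2}\in\Sd\,.
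\]
For any $f\in\dot{\mathrm H}^1(\R^d)\setminus\{0\}$, there is a unique pair $(\lambda,y)$ such that
\[
\int_{\R^d}\Pi_{\lambda,y}\,|f|^p\,d\xi=0\,.
\]
This is the conformal barycenter of \cite{Hersch} and \cite{DE}. We denote the corresponding function $g_{\lambda,y}$ by $g_f$. The $d+1$ moment conditions say exactly that the relative entropy $\int|f|^p\log(|f|^p/g_{\lambda,y}^p)\,d\xi$, when it is finite, is stationary in $(\lambda,y)$. Thus $g_f$ plays the role of the best matching Gaussian and Barenblatt profiles of \cite{DT}. Let $\mathsf S_d=A\,|\Sd|^{2/d}$ be the optimal constant in the Euclidean Sobolev inequality.

\begin{cor}\label{Cor:Euclidean}
Let $d\ge40$. For any $f\in\dot{\mathrm H}^1(\R^d)\setminus\{0\}$,
\[
\|\nabla f\|_{\mathrm L^2(\R^d)}^2-\mathsf S_d\,\|f\|_{\mathrm L^p(\R^d)}^2\ge\big(1-2^{-2/d}\big)\int_{\R^d}\Big|\nabla\Big(\frac f{g_f}\Big)\Big|^2\,g_f^2\,d\xi\,.
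\]
The constant is optimal, and equality holds only if $f$ is a multiple of $g_f$.
\end{cor}

\begin{proof}
Define $u$ on $\Sd$ by $u\circ\Pi_{\lambda,y}=f/g_f$, so that $b[u]=0$. The integral on the right hand side is $|\Sd|\,\|\nabla u\|_2^2$, and the left hand side is $|\Sd|\,\big(\|\nabla u\|_2^2-A\,(\|u\|_p^2-\|u\|_2^2)\big)$. The statement is therefore equivalent to \eqref{Main}, with its optimal constant and its cases of equality.
\end{proof}

\subsection{Spherical case: the heat equation}

Let $\rho$ solve $\partial_t\rho=\Delta\rho$ on $\Sd$ with a probability density $\rho_0$ as initial datum, and consider the entropy
\[
\mathcal F[\rho]:=1-\int\rho^{1-2/d}\,d\omega\,.
\]
Sobolev's inequality shows that $\mathcal F[\rho(t,\cdot)]\le\mathcal F[\rho_0]\,e^{-2\,d\,t}$. For centered data we obtain the best possible improvement of this estimate.

\begin{cor}\label{Cor:Heat}
Assume either that $d\ge40$ and $\int x\,\rho_0\,d\omega=0$, or that $d\ge3$ and $\rho_0$ is even. Then
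\[
\mathcal F[\rho(t,\cdot)]\le\mathcal F[\rho_0]\,\exp\big(-\,2^{1+2/d}\,d\,t\big)\quad\forall\,t\ge0\,.
\]
The constant $2^{1+2/d}\,d$ cannot be replaced by a larger one.
\end{cor}

\begin{proof}
Both conditions on $\rho_0$ are preserved by the flow. With $u=\rho^{1/p}$, we have $\mathcal F[\rho]=\|u\|_p^2-\|u\|_2^2$ and $\frac d{dt}\mathcal F[\rho]=-\,2\,(p-2)\,\|\nabla u\|_2^2$ for $t>0$. Since $(p-2)\,A=d$, the estimate follows from Theorem~\ref{Thm:Main} or Theorem~\ref{Thm:Even}. A larger constant, after differentiation at $t=0$, would improve Theorem~\ref{Thm:Even} for smooth positive functions. By density, this contradicts \eqref{TwoBubbles}.
\end{proof}

\medskip We end with a comment on the restriction $d\ge40$. It comes from the choice of the penalization. The parameter $\theta$ has to be large enough for \eqref{bN} to control the center of mass, and small enough for \eqref{Dichotomy} to allow only one large eigenvalue. With our estimates, these two requirements are compatible only in high dimensions. In view of Proposition~\ref{Prop:Aubin} and Theorem~\ref{Thm:Even}, we expect \eqref{Main} to hold for every $d\ge3$. For $3\le d\le39$ and functions which are not even, this is left open.

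\begin{thebibliography}{99}\small

\bibitem[Aubin(1979)]{Aubin}
T.~Aubin, Meilleures constantes dans le th\'eor\`eme d'inclusion de Sobolev et un th\'eor\`eme de Fredholm non lin\'eaire pour la transformation conforme de la courbure scalaire, \emph{J. Funct. Anal.} 32 (1979).

\bibitem[B\'erard and Meyer(1982)]{BM}
P.~B\'erard and D.~Meyer, In\'egalit\'es isop\'erim\'etriques et applications, \emph{Ann. Sci. \'Ecole Norm. Sup.} 15 (1982).

\bibitem[Bianchi and Egnell(1991)]{BE}
G.~Bianchi and H.~Egnell, A note on the Sobolev inequality, \emph{J. Funct. Anal.} 100 (1991).

\bibitem[Bonforte et~al.(2025)]{BDNS}
M.~Bonforte, J.~Dolbeault, B.~Nazaret and N.~Simonov, Stability in Gagliardo--Nirenberg--Sobolev inequalities: flows, regularity and the entropy method, \emph{Mem. Amer. Math. Soc.} (2025).

\bibitem[Brezis and Lieb(1985)]{BL}
H.~Brezis and E.~H. Lieb, Sobolev inequalities with remainder terms, \emph{J. Funct. Anal.} 62 (1985).

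\bibitem[Chang and Gui(2023)]{CG}
S.-Y.~A. Chang and C.~Gui, A sharp inequality on the exponentiation of functions on the sphere, \emph{Comm. Pure Appl. Math.} 76 (2023).

\bibitem[Chang and Yang(1987)]{CY87}
S.-Y.~A. Chang and P.~C. Yang, Prescribing Gaussian curvature on $S^2$, \emph{Acta Math.} 159 (1987).

\bibitem[Chang and Yang(1991)]{CY91}
S.-Y.~A. Chang and P.~C. Yang, A perturbation result in prescribing scalar curvature on $S^n$, \emph{Duke Math. J.} 64 (1991).

\bibitem[Dolbeault et~al.(2017)]{DEL}
J.~Dolbeault, M.~J. Esteban and M.~Loss, Interpolation inequalities on the sphere: linear vs.\ nonlinear flows, \emph{Ann. Fac. Sci. Toulouse Math.} 26 (2017).

\bibitem[Dolbeault et~al.(2025)]{DEFFL}
J.~Dolbeault, M.~J. Esteban, A.~Figalli, R.~L. Frank and M.~Loss, Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence, \emph{Camb. J. Math.} 13 (2025).

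\bibitem[Dolbeault and Toscani(2016)]{DT}
J.~Dolbeault and G.~Toscani, Stability results for logarithmic Sobolev and Gagliardo--Nirenberg inequalities, \emph{Int. Math. Res. Not.} (2016).

\bibitem[Douady and Earle(1986)]{DE}
A.~Douady and C.~J. Earle, Conformally natural extension of homeomorphisms of the circle, \emph{Acta Math.} 157 (1986).

\bibitem[Dovetta and Serra(2026)]{DS}
S.~Dovetta and E.~Serra, Existence of optimizers for the sharp stability constant in the logarithmic Sobolev inequality, arXiv:2606.23225.

\bibitem[Frank and Lieb(2012)]{FL}
R.~L. Frank and E.~H. Lieb, A new, rearrangement-free proof of the sharp Hardy--Littlewood--Sobolev inequality, in \emph{Spectral Theory, Function Spaces and Inequalities}, Birkh\"auser, 2012.

\bibitem[Gui and Moradifam(2018)]{GM}
C.~Gui and A.~Moradifam, The sphere covering inequality and its applications, \emph{Invent. Math.} 214 (2018).

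\bibitem[Hang and Wang(2022)]{HW}
F.~Hang and X.~Wang, Improved Sobolev inequality under constraints on the sphere, \emph{Int. Math. Res. Not.} (2022).

\bibitem[Hebey(1999)]{Hebey}
E.~Hebey, \emph{Nonlinear Analysis on Manifolds: Sobolev Spaces and Inequalities}, Courant Lecture Notes 5, 1999.

\bibitem[Hersch(1970)]{Hersch}
J.~Hersch, Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes, \emph{C. R. Acad. Sci. Paris} 270 (1970).

\bibitem[K\"onig(2022)]{K1}
T.~K\"onig, Stability for the Sobolev inequality: existence of a minimizer, preprint 2022, published in \emph{J. Eur. Math. Soc.}

\bibitem[K\"onig(2023)]{K2}
T.~K\"onig, On the sharp constant in the Bianchi--Egnell stability inequality, \emph{Bull. Lond. Math. Soc.} 55 (2023).

\bibitem[Ritor\'e and Ros(1992)]{RR}
M.~Ritor\'e and A.~Ros, Stable constant mean curvature tori and the isoperimetric problem in three space forms, \emph{Comment. Math. Helv.} 67 (1992).

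\bibitem[Viana(2023)]{Viana}
C.~Viana, Isoperimetry and volume preserving stability in real projective spaces, \emph{J. Differential Geom.} 125 (2023).

\end{thebibliography}
\end{document}
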